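# Universally defining ℤ in ℚ with three quantifiers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathbb Z$ has a universal definition in $\mathbb Q$ with 3 quantifiers, and that every ring of $S$-integers of a global field has one with 4 quantifiers. The best previous bound in both cases was 7. One quantifier is known not to suffice, so the optimal number for $\mathbb Z$ is 2 or 3.

## 1. Introduction

Let $K$ be a global field and $S$ a finite set of finite places. Let $\mathcal O_S$ be the ring of elements integral at all finite places outside $S$. Call $D\subseteq K$ an *$\exists_m$-set* if it is defined by an existential formula of the language of rings with $m$ quantifiers and parameters from $K$. Thus $\mathcal O_S$ is universally definable with $m$ quantifiers exactly when $K\setminus\mathcal O_S$ is an $\exists_m$-set.

Koenigsmann [K] proved that $\mathbb Z$ is universally definable in $\mathbb Q$. Park [Pa], Eisenträger–Morrison [EM] and Daans [D1] extended this to global fields. The number of quantifiers was then reduced as follows.

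| Source | Quantifiers | Scope |
|---|---|---|
| Daans [D1] | 37 | all $\mathcal O_S\subseteq K$ |
| Zhang–Sun [ZS] | 32 | $\mathbb Z\subseteq\mathbb Q$ |
| Daans [D2] | 10 | all $\mathcal O_S\subseteq K$ |
| Sun [S2], July 2026 | 7 | all $\mathcal O_S\subseteq K$ |

To our knowledge, Sun's bound is the best so far. We prove the following.

**Theorem A.** *There is $\Phi\in\mathbb Z[T,Y_1,Y_2,Y_3]$ such that for all $t\in\mathbb Q$,*
$$t\in\mathbb Z\iff\forall y_1,y_2,y_3\in\mathbb Q:\ \Phi(t,y_1,y_2,y_3)\ne0 .$$

**Theorem B.** *Let $K$ be a global field of any characteristic and $S$ a finite set of finite places. There is $\Phi\in K[T,Y_1,\dots,Y_4]$ such that for all $t\in K$,*
$$t\in\mathcal O_S\iff\forall y_1,\dots,y_4\in K:\ \Phi(t,y_1,\dots,y_4)\ne0 .$$

Daans [D2, Question 5.7] asked for the least number of quantifiers needed for $\mathbb Z$, and showed that it is at least 2. By Theorem A it is 2 or 3. We do not decide between these values.

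We also improve Sun's result [S2] that the $\forall_9\exists_7$-theory of $\mathbb Q$ is undecidable.

**Corollary C.** *The $\forall_9\exists_3$-theory of $\mathbb Q$ is undecidable.*

The proofs do not use the recent work on Hilbert's tenth problem over $\mathbb Q$ and on existential definitions of $\mathbb Z$ (see [O, BB]).

**Method.** We construct surfaces depending on $t$. When $t$ is integral, a reciprocity law rules out rational points. When $t$ has a suitable pole, the obstruction disappears and we prove that a rational point exists. The idea of defining sets by Brauer–Manin obstructions on Châtelet surfaces is due to Poonen [Po].

Châtelet surfaces detect poles at places inert in a given quadratic extension, using three quantifiers (§3). One more quantifier lets the extension vary, which gives Theorem B. For Theorem A we fix the extension $\mathbb Q(\sqrt2)$ and detect poles at its split primes by a second surface, fibred in curves of genus one (§§4–5). To find points on it we follow the descent-fibration method of [CSkS], using the Green–Tao theorem as in [HSW]. A theorem of Tian replaces the usual finiteness hypothesis on Tate–Shafarevich groups.

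## 2. Results used

Finite places are identified with normalised valuations. Besides approximation theorems, genus theory and the Weil bound, we use the following.

**(F1)** [D2, Proposition 2.2 and Corollary 2.4], based on [DDF]. Allowing division in a formula does not increase the number of quantifiers needed. For $m\ge1$, every $\exists_m$-set in a global field has the form $\{t:\exists y\in K^m\ \Phi(t,y)=0\}$ for one polynomial $\Phi$. Clearly a finite union of $\exists_m$-sets is an $\exists_m$-set.

**(F2)** [D2, Proposition 4.2]. The valuation ring $\mathcal O_v\subseteq K$ of a finite place is an $\exists_3$-set. Hence so is $\{t:v(t)<0\}=\{t\ne0:(\pi t)^{-1}\in\mathcal O_v\}$, where $v(\pi)=1$.

**(F3)** Class field theory. For a quadratic étale $K$-algebra $L$ and $b\in K_v^\times$, let $(L,b)_v$ be $1$ if $b$ is a norm from $L\otimes K_v$, and $-1$ otherwise. If $v$ is inert (unramified and not split), this equals $(-1)^{v(b)}$. A family of signs has the form $((L,b)_v)_v$ with $b\in K^\times$ if and only if it is trivial at all split places and at almost all places, and has product $1$. An element of $K^\times$ that is everywhere a local norm is a norm.

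**(F4)** Amer–Brumer and Springer [EKM, Theorem 17.14 and Corollary 18.5]. Over any field, two quadratic forms with a common nontrivial zero in an extension of odd degree have one in the ground field.

**(F5)** Green–Tao [GT, Corollaries 1.7 and 1.9]. Let $\psi_1,\dots,\psi_4:\mathbb Z^2\to\mathbb Z$ be affine-linear. Suppose their linear parts are pairwise independent and are all positive at some point of $\mathbb R^2$. Suppose no prime divides every value of $\psi_1\psi_2\psi_3\psi_4$. Then the $\psi_i$ are simultaneously prime at some point of $\mathbb Z^2$.

**(F6)** Tian [T, Theorem 1.3]. Let $n$ be a product of distinct primes, one $\equiv7$ and the others $\equiv1\pmod 8$. Let $\mathcal A$ be the class group of $\mathbb Q(\sqrt{-2n})$. If $\mathcal A[4]/\mathcal A[2]$ has order 2, then the Tate–Shafarevich group of $2ny^2=x^3-x$ over $\mathbb Q$ is finite of odd order.

## 3. Châtelet surfaces and the proof of Theorem B

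For $a\in K$ with $1+4a\ne0$, put $L_a=K[Z]/(Z^2-Z-a)$. Its norm form is
$$N_a(y,z)=y^2+yz-az^2 .$$
For a finite place $v$, put $m_v=\max(0,-v(a))$. In $K_v$, and in every finite extension of it,
$$v(\epsilon)>m_v\ \Longrightarrow\ 1+\epsilon\text{ is a value of }N_a. \tag{1}$$
Indeed $N_a(1,\epsilon z)=1+\epsilon(z-a\epsilon z^2)$, and $z-a\epsilon z^2=1$ is soluble by Hensel's lemma.

### 3.1. A local–global lemma

For number fields the next lemma follows from [CCS, CSaS]. We give a proof valid in every characteristic. It constructs a point of odd degree by interpolation, in the spirit of Salberger [Sa].

**Lemma 3.1.** *Let $L=L_a$ be a field in which all archimedean places of $K$ split. Let $P_1,P_2\in K[X]$ be coprime, irreducible, separable quadratics, and suppose the leading coefficient of $P_1P_2$ is not a norm from $L$. Suppose that for each finite $v$ there is $x_v\in K_v$ with $P_1(x_v)P_2(x_v)\neq0$ and*
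$$(L,P_1(x_v))_v=(L,P_2(x_v))_v=:e_v,$$
*where almost all $e_v$ are $1$ and $\prod e_v=1$. Then $N_a(y,z)=P_1(x)P_2(x)$ is soluble in $K$.*

*Proof.* By (F3), choose $b\in K^\times$ with $(L,b)_v=e_v$ for all finite $v$. Write $P_i=\kappa_iQ_i$ with $Q_i$ monic, and put $K_i=K[X]/(Q_i)=K(\rho_i)$.

For almost all $v$ we may replace $x_v$, without changing $e_v$, by an integral element at which $Q_1$ and $Q_2$ are units. By the projection formula for norm residue symbols,
$$\prod_{u\mid v}(L\otimes K_i,\,x_v-\rho_i)_u=(L,Q_i(x_v))_v=e_v\,(L,\kappa_i)_v .$$
The product over all $v$ is $1$. So (F3), applied over $K_i$, gives $b_i\in K_i^\times$ such that for every finite $v$,
$$(x_v-\rho_i)^3=b_iN_a(y_{i,v},z_{i,v})\qquad\text{with } y_{i,v},z_{i,v}\in K_i\otimes K_v .$$

Choose a nonempty finite set $T$ of finite places such that, away from $T$:

- $a$ and the coefficients of the $Q_i$ are integral;
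- $1+4a$, $b$, $b_i$, $\kappa_i$, $\operatorname{disc}Q_i$ and $\operatorname{Res}(Q_1,Q_2)$ are units.

Choose a finite place $v_1\notin T$ that splits in $L$. Put $R=\mathcal O_{T\cup\{v_1\}}$ and $R_i=R[\rho_i]$, the integral closure of $R$ in $K_i$.

By strong approximation, $R_i$ is dense in $\prod_{v\in T}K_i\otimes K_v$. Choose $0\ne y_i\in R_i$ close to $(y_{i,v})_{v\in T}$. Then choose $z_i\in1+y_iR_i$ close to $(z_{i,v})_{v\in T}$. Since $R[X]/(Q_1Q_2)=R_1\times R_2$, there is a unique $h\in R[X]$ of degree at most 3 with
$$h(\rho_i)=b_iN_a(y_i,z_i)\qquad(i=1,2).$$
For $v\in T$, the polynomial $h$ is close to $(x_v-X)^3$. With good enough approximations, $h$ has degree 3, and for $v\in T$ each root $\xi\in\overline{K_v}$ satisfies
$$v\bigl(P_i(\xi)/P_i(x_v)-1\bigr)>m_v. \tag{2}$$

Let $K'=K(\xi)$, where $\xi$ is a root of an irreducible factor of $h$ of odd degree. Then $P_i(\xi)\neq 0$. We claim that $P_i(\xi)/b$ is a local norm from $L\otimes K'$ at every place $u$ of $K'$.

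Above $T$ this follows from (1), (2) and the choice of $b$. Archimedean places and places above $v_1$ are split. At any other $u$, the extension is unramified and $b$ is a unit, so we may assume that $u(P_i(\xi))$ is odd. This forces $u(\xi)\ge0$ and $u(Q_i(\xi))>0$. Then $\rho_i\mapsto\bar\xi$ defines a homomorphism from $R_i$ to the residue field of $u$, and it kills $h(\rho_i)$. The images of $y_i,z_i$ form a nontrivial zero of $N_a$. Hence $u$ splits, which proves the claim.

By (F3), each $P_i(\xi)/b$ is a value of $N_a$ over $K'$. So the two quadratic forms
$$X_0^2P_i(X_1/X_0)-bN_a(Y_i,Z_i)\qquad(i=1,2)$$
in six variables have a common nontrivial zero over $K'$. By (F4) they have one over $K$. At this zero $(X_0,X_1)\ne(0,0)$, since $N_a$ is anisotropic. Moreover $X_0\ne0$, since $\kappa_1\kappa_2$ is not a norm. For $x=X_1/X_0$, the product $P_1(x)P_2(x)$ is therefore a norm. ∎

### 3.2. Detecting poles at inert places

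Fix a finite place $v_0$. Let $a\in K$ with $1+4a\ne0$, and let $c,d\in K^\times$. Call $(a,c,d)$ *admissible* if the following three conditions hold.

1. All archimedean places split in $L_a$, and $v_0$ is inert.
2. We have $v_0(c)=1$ and $v_0(d)=-1$. The element $e=(1+cd)/(c^2d)$ is $v_0$-integral, and $X^2+X+e$ is irreducible modulo $v_0$.
3. Every finite $v\ne v_0$ satisfies at least one of:
   - (a) $v$ splits in $L_a$;
   - (b) $v$ is unramified in $L_a$ and $v(c)=v(d)=0$;
   - (c) $v(c)>2m_v$ and $v(d)>m_v$.

**Proposition 3.2.** *Let $(a,c,d)$ be admissible, and let $\lambda\in K$ satisfy $v_0(\lambda-1)>0$. Put $P_1=X^2+c\lambda X+c$ and $P_2=1+dP_1$. Consider*
$$N_a(y,z)=P_1(x)P_2(x). \tag{3}$$

*(i) If $v(\lambda)\ge0$ at every finite place that does not split in $L_a$, then (3) has no solution in $K$.*

*(ii) If $w(\lambda)<0$ at some inert place $w$ with $w(c)=w(d)=0$, then (3) has a solution in $K$.*

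*Proof.* The polynomial $P_1$ is Eisenstein at $v_0$, and
$$P_2(cX)=c^2d\,(X^2+\lambda X+e).$$
So both polynomials are irreducible, and $v_0(P_2(x))$ is odd for all $x\in K_{v_0}$. They are coprime, and they are separable because their linear coefficients are nonzero. The leading coefficient $d$ of $P_1P_2$ is not a norm at $v_0$.

(i) Given a solution, $P_1(x)$ and $P_2(x)$ are nonzero and have the same norm residue symbol at each place. At $v_0$ this symbol is $-1$. We show that at every other place $v$ one of the two is a norm, which contradicts (F3). Split places are clear.

In case (b), if $v(x)<0$ then $v(P_1(x))=2v(x)$. If $v(x)\ge0$, then $P_1(x)$ or $P_2(x)$ is a unit.

In case (c), apply (1) to $P_1(x)/x^2=1+c\lambda/x+c/x^2$ if $v(x)<0$. If $v(x)\ge0$, apply it to $P_2(x)=1+dP_1(x)$.

(ii) We apply Lemma 3.1. Take $x_{v_0}=0$, which gives $e_{v_0}=-1$. Take $x_w$ with $w(x_w)=-1-w(\lambda)\ge0$. Then $w(P_1(x_w))=w(P_2(x_w))=-1$, so $e_w=-1$.

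It remains to arrange $e_v=1$ at every other finite place. In case (a), take any $x_v$ that is not a root of $P_1P_2$. In case (b), take $v(x_v)$ very negative.

In case (c), if $v(c\lambda)>m_v$, take $x_v=1$ and use (1). Otherwise $2v(c\lambda)<v(c)$, and the Newton polygon shows that $P_1$ has a simple root in $K_v$. So $P_1$ takes every sufficiently small value on $K_v$. Choose $x_v$ so that $P_1(x_v)$ is a small nonzero square. Then $P_2(x_v)$ is a norm by (1). ∎

### 3.3. Proof of Theorem B

Choose a finite place $v_0\notin S$ and a uniformiser $\pi\in K$ at $v_0$. Choose $a_0\in\mathcal O_{v_0}$ with $Z^2-Z-a_0$ irreducible modulo $v_0$. Put $C(a)=(1+4a)/a^4$, and define $c_0,d_0\in K^\times$ by
$$c_0C(a_0)=\pi,\qquad d_0C(a_0)=-1/(\pi+a_0\pi^2).$$
For $a=a_0$, the pair $(c,d)=(c_0C(a),d_0C(a))$ has $e=-a_0$, so it satisfies condition 2. Hence there is an open neighbourhood $U_{v_0}\subseteq K_{v_0}$ of $a_0$ on which condition 2 holds and $a\equiv a_0$ modulo $v_0$.

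Let $\Sigma$ consist of $S$, the real places, and the finite places $v\ne v_0$ at which one of $\pi,c_0,d_0$ is not a unit. For $v\in\Sigma$, let $U_v\subseteq K_v$ be $\{a:v(a)>0\}$ if $v$ is finite, and $(-\tfrac14,\infty)$ if $v$ is real. Then $v$ splits in $L_a$ whenever $a\in U_v$.

By weak approximation, choose $a_1\in K$ and a monic separable quadratic $q\in K[X]$ such that, for each $v\in\Sigma\cup\{v_0\}$, we have $a_1\in U_v$ and $q$ has no root in $K_v$. The function $1/q$ is bounded on each of these $K_v$. So there is $\epsilon\in K^\times$ such that
$$a(s):=a_1+\epsilon/q(s)\in U_v\qquad\text{for all }s\in K,\ v\in\Sigma\cup\{v_0\}.$$

*Claim 1. For each $s\in K$ and $a=a(s)$, the triple $(a,c_0C(a),d_0C(a))$ is admissible.*

Only condition 3 at finite places $v\notin\Sigma\cup\{v_0\}$ needs checking.

- If $v(a)>0$, then (a) holds.
- If $v(a)=v(1+4a)=0$, then (b) holds.
- If $v(a)=0<v(1+4a)$, then $v(C(a))>0=m_v$, so (c) holds.
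- If $v(a)<0$, then $v(C(a))\ge3m_v>0$, so (c) holds.

*Claim 2. For almost all finite $w$ there is $s\in K$ such that $a(s)$ is $w$-integral and $Z^2-Z-a(s)$ is irreducible modulo $w$.*

We may assume that $a_1$ and $q$ are $w$-integral and that $\epsilon$ and $\operatorname{disc} q$ are units. Let $k$ be the residue field. The plane quartic $q(s)(Z^2-Z-a_1)=\epsilon$ is geometrically irreducible over $k$, because $a(s)$ has a simple pole. By the Weil bound it has $|k|+O(|k|^{1/2})$ points, with an absolute implied constant. If the claim failed at $w$, all but at most four $s\in k$ would give two points each. This is impossible for large $|k|$, which proves the claim.

For $w$ and $s$ as in Claim 2, $w$ is inert in $L_{a(s)}$ and $C(a(s))$ is a unit at $w$. Let $E$ be the finite set consisting of $v_0$, the finite places in $\Sigma$, and the exceptions to Claim 2.

Let $D$ be the set of $t\in K$ for which there exist $s,x,y,z\in K$ satisfying (3) with
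$$a=a(s),\quad c=c_0C(a(s)),\quad d=d_0C(a(s)),\quad\lambda=1+\pi t .$$
This is an $\exists_4$-set. By Proposition 3.2(i), it is disjoint from $\mathcal O_S$. By Proposition 3.2(ii), it contains every $t\in\mathcal O_{v_0}$ with a pole outside $E$. Hence
$$K\setminus\mathcal O_S=D\cup\bigcup_{v\in E\setminus S}\{t:v(t)<0\}.$$
Theorem B follows from (F1) and (F2). ∎

## 4. A second surface: the obstruction

From now on $K=\mathbb Q$. Call a prime *split* if it is $\equiv\pm1\pmod8$, and *inert* if it is $\equiv\pm3\pmod 8$. Write $x\sim y$ if $x,y$ are nonzero rationals and $x/y$ is a square. Let $(\,,)_v$ be the Hilbert symbol.

For an integer $m\equiv\pm1\pmod8$, put $\eta(m)=1$ if $m\equiv\pm1\pmod{16}$, and $\eta(m)=-1$ otherwise. The function $\eta$ is multiplicative. Since $2+\sqrt2=(\zeta_{16}+\zeta_{16}^{-1})^2$, for a split prime $p$ and either choice of $\sqrt2$ modulo $p$ we have
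$$\left(\frac{2+\sqrt2}{p}\right)=\eta(p). \tag{4}$$

Put
$$f_1=y^2+4yz+2z^2,\qquad f_2=y^2-4yz+2z^2,\qquad f=f_1f_2=y^4-12y^2z^2+4z^4 .$$
For a parameter $\tau\in\mathbb Q$, we study the system
$$f_1(y,z)\sim3s(1-s),\qquad f_2(y,z)\sim3(\tau^2-s) \tag{$*_\tau$}$$
in the rational unknowns $s,y,z$.

**Lemma 4.1.** *Let $y,z$ be coprime integers.*

*(i) If an odd prime $p$ divides one of $f_1(y,z)$, $f_2(y,z)$, then $p$ is split. The other value is prime to $p$ and has Legendre symbol $\eta(p)$.*

*(ii) $f(y,z)$ is a square in $\mathbb Q_2^\times$.*

*Proof.* (i) By the symmetry $y\mapsto-y$, assume that $p$ divides $f_1=(y+2z)^2-2z^2$. Then $p\nmid z$, the prime $p$ is split, and $y\equiv-(2+\sqrt2)z$ for a suitable $\sqrt2$. Thus $f_2\equiv-8yz\equiv8(2+\sqrt2)z^2$. Now use (4).

(ii) If $y$ is odd, then $f\equiv1\pmod8$. If $y=2y'$, then $z$ is odd and $f(y,z)=4f(z,y')$. ∎

The next lemma is a form of the identity behind Rédei reciprocity; compare [St]. Bars denote conjugation. We write $\mathbb Q[\sqrt m]$ for the algebra $\mathbb Q[X]/(X^2-m)$, also when $m$ is a square.

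**Lemma 4.2.** *Let $m\in\mathbb Q^\times$, $\alpha\in\mathbb Q[\sqrt2]$ and $\beta\in\mathbb Q[\sqrt m]$. Suppose that $\alpha\bar\alpha\sim\beta\bar\beta$ and $\alpha+\bar\alpha\ne0$. Then there are $\rho\in\mathbb Q^\times$ with $\alpha\bar\alpha=\rho^2\beta\bar\beta$, and signs $I_v$, almost all $1$ and with product $1$, such that*
$$I_v=\begin{cases}(\alpha,m)_v&\text{if }2\text{ is a square in }\mathbb Q_v,\\ (\beta,2)_v&\text{if }m\text{ is a square in }\mathbb Q_v,\\ (\rho,2)_v&\text{if }2m\text{ is a square in }\mathbb Q_v.\end{cases}$$
*In the first two cases, either square root may be used to map $\alpha$ or $\beta$ into $\mathbb Q_v$.*

*Proof.* Choose the sign of $\rho$ so that $W=\alpha+\bar\alpha+\rho(\beta+\bar\beta)$ is nonzero. Put
$$I_v=(W,m)_v\,(\rho W,2)_v .$$
Hilbert reciprocity gives $\prod I_v=1$, and the third case is immediate. We have
$$(\alpha+\rho\beta)(\alpha+\rho\bar\beta)=\alpha W,\qquad(\alpha+\rho\beta)(\bar\alpha+\rho\beta)=\rho\beta W .$$
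In the first case, the first identity gives $(\alpha W,m)_v=1$. In the second case, the second identity gives $(\rho\beta W,2)_v=1$. ∎

**Proposition 4.3.** *Let $\tau$ be an integer with $\tau\equiv1\pmod{16}$ and $\tau\equiv-1\pmod3$. Suppose no inert prime $p>3$ divides $\tau(\tau+1)$. Then $(*_\tau)$ has no solution.*

*Proof.* Suppose there is a solution, and scale $y,z$ to be coprime integers. Write $s=mr^2$ with $m$ a squarefree integer, and put $\sigma=r\sqrt m$. Define
$$\gamma=8z^2+(6z^2-y^2)\sqrt2,\qquad\alpha=(2+\sqrt2)\gamma,\qquad\beta=\sqrt m\,(1+\sigma)(\tau+\sigma).$$
Then
$$\gamma\bar\gamma=-2f,\qquad\alpha\bar\alpha=-4f,\qquad\beta\bar\beta=-m(1-s)(\tau^2-s)\sim-f .$$
Also $\alpha+\bar\alpha=4(14z^2-y^2)\ne0$. So Lemma 4.2 applies.

We first note that
$$\text{every prime }p>3\text{ dividing }m\text{ divides }f. \tag{5}$$
Indeed, $v_p(s)$ is odd. If it is positive, then $v_p(f_1)$ is odd. If it is negative, then $v_p(\tau^2-s)=v_p(s)$ because $\tau$ is an integer, so $v_p(f_2)$ is odd.

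We now compute every $I_v$.

*The real place.* Here $I_\infty=(\alpha,m)_\infty$, which is $1$ if $m>0$. If $m<0$, then $f<0$. So $\gamma\bar\gamma>0$ and $\gamma+\bar\gamma=16z^2\ge0$, whence $\alpha>0$. In both cases $I_\infty=1$.

*Split primes $p$.* Since $y,z$ are coprime, $\gamma$ and $\bar\gamma$ are not both divisible by $p$ in $\mathbb Z_p$. Choose $\sqrt2\in\mathbb Z_p$ so that $\gamma$, and hence $\alpha$, is a unit. If $p\nmid m$, then $I_p=1$. If $p\mid m$, then (5) gives $\bar\gamma\equiv0$, so $\gamma\equiv16z^2\pmod p$. By (4), $I_p=\eta(p)$.

*Inert primes $p>3$.* By Lemma 4.1 and (5), $p\nmid fm$. In particular, $\mathbb Q_p(\sqrt m)$ is unramified over $\mathbb Q_p$. We claim that $v_p(\beta)$ is even for a suitable choice of $\sqrt m$.

If $v_p(s)\ne0$, or if $m$ is not a square in $\mathbb Q_p$, then
$$v_p(1+\sigma)=v_p(\tau+\sigma)=\min(0,v_p(\sigma)),$$
and the claim follows. Otherwise $\sigma\in\mathbb Z_p^\times$. The sets $\{1,\tau\}$ and $\{-1,-\tau\}$ are disjoint modulo $p$. So one of $\pm\sigma$ avoids $\{-1,-\tau\}$ modulo $p$, and for that choice $\beta$ is a unit.

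If $m$ is a square in $\mathbb Q_p$, we get $I_p=(\beta,2)_p=1$. If not, then $2m$ is a square and $v_p(\rho)=-v_p(\beta)$ is even. So $I_p=(\rho,2)_p=1$.

*The prime $3$.* Since $3\nmid f$, both $v_3(s(1-s))$ and $v_3(\tau^2-s)$ are odd. The first condition excludes $v_3(s)<0$, and the second excludes $v_3(s)>0$. Hence $s\equiv1\pmod3$. So $3\nmid m$, and we can choose $\sqrt m\in\mathbb Z_3^\times$ with $\sigma\equiv1\pmod3$. Then $1+\sigma$ and $\tau-\sigma$ are units, so $v_3(\beta)=v_3(\tau^2-s)$ is odd. Thus $I_3=-1$.

*The prime $2$.* We claim that $s$ is a square in $\mathbb Q_2$. This is clear if $v_2(1-s)\ge3$. Otherwise
$$(1-s)(\tau^2-s)=(1-s)^2\Bigl(1+\frac{\tau^2-1}{1-s}\Bigr)$$
is a square, since $v_2(\tau^2-1)\ge5$. As $f\sim s(1-s)(\tau^2-s)$, the claim follows from Lemma 4.1(ii).

So $m\equiv1\pmod8$. Since $(1+\sigma)+(1-\sigma)=2$, we can choose $\sqrt m\in\mathbb Z_2^\times$ with $v_2(1+\sigma)\le1$. Then
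$$(1+\sigma)(\tau+\sigma)=(1+\sigma)^2\Bigl(1+\frac{\tau-1}{1+\sigma}\Bigr)$$
is a square, so $I_2=(\sqrt m,2)_2$. This is $1$ exactly when $\sqrt m\equiv\pm1\pmod8$, that is, when $m\equiv1\pmod{16}$. Thus $I_2=\eta(m)$.

We have seen that all prime factors of $m$ are split. Since $\eta(-1)=1$,
$$\prod_vI_v=-\eta(m)\prod_{p\mid m}\eta(p)=-1 .$$
This contradicts Lemma 4.2. ∎

## 5. The second surface: existence of points

**Lemma 5.1.** *Let $n$ be a product of four distinct primes, one $\equiv7$ and three $\equiv1\pmod8$. Join two of these primes $p,p'$ by an edge when $\bigl(\frac p{p'}\bigr)=-1$; this relation is symmetric. Suppose the resulting graph is a path on four vertices. Let $g_1,g_2$ be integers with $g_1g_2=-n$ and*
$$\Bigl(\frac{g_2}p\Bigr)=\eta(p)\ \text{ for }p\mid g_1,\qquad\Bigl(\frac{g_1}p\Bigr)=\eta(p)\ \text{ for }p\mid g_2 . \tag{6}$$
*Then there is $y\in\mathbb Q$ with $f_1(y,1)\sim g_1$ and $f_2(y,1)\sim g_2$.*

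*Proof.* For a positive divisor $d$ of $n$ and a prime $p\mid n$, consider the condition
$$\Bigl(\frac dp\Bigr)=1\ \text{ if }p\nmid d,\qquad\Bigl(\frac{n/d}p\Bigr)=1\ \text{ if }p\mid d. \tag{7}$$
It says that $p$ meets an even number of the edges joining primes of $d$ to primes of $n/d$. If it holds at three vertices, it holds at the fourth, since every edge has two ends. A nonempty set of edges of a path always meets some vertex exactly once. So (7) holds at all vertices if and only if $d\in\{1,n\}$.

Let $\mathcal A$ be the class group of $\mathbb Q(\sqrt{-2n})$. By genus theory (recalled in [T, §1]), the elements of $\mathcal A[2]$ correspond bijectively to the positive divisors $d$ of $n$, via the ideals of norm $d$. Since $2$ is a square modulo each $p\mid n$, the class attached to $d$ lies in $2\mathcal A$ exactly when (7) holds for all $p\mid n$. Hence $\mathcal A[4]/\mathcal A[2]\cong\mathcal A[2]\cap2\mathcal A$ has order 2, and (F6) applies.

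Consider the smooth projective genus one curve $W^2=-nf(y,z)$. The quartic $-nf$ has invariants $I=192n^2$ and $J=0$. So the Jacobian is
$$Y^2=X^3-27IX=X^3-6^4(2n)^2X,$$
which is isomorphic to the curve in (F6). Our curve has points everywhere locally:

- over $\mathbb R$, because $f(1,1)<0$;
- over $\mathbb Q_2$, because $-nf(1,0)\equiv1\pmod8$;
- at $p\mid n$, because $f$ has a linear factor over $\mathbb Q_p$;
- at all other primes, by good reduction, since $\operatorname{disc}f$ is a power of 2.

Its class in the Tate–Shafarevich group is killed by 2, so it is trivial by (F6). Since $f$ has no rational linear factor, there are coprime integers $y,z$ with $f(y,z)\sim-n$.

Write $f_i$ for $f_i(y,z)$, and put $e=f_1g_1$, so that $e\sim f_2g_2$. By Lemma 4.1(i), $f_1$ and $f_2$ have no common odd prime factor. So $e$ has even valuation at all odd primes not dividing $n$. Thus $e\sim\pm2^jd$ for some $j\in\{0,1\}$ and some positive $d\mid n$.

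Let $p\mid n$. Exactly one of $f_1,f_2$ and exactly one of $g_1,g_2$ is prime to $p$. Both have Legendre symbol $\eta(p)$, by Lemma 4.1(i) and (6). Their product is $\sim e$ or $\sim-ne$. Hence whichever of $e$ and $-ne$ has even valuation at $p$ is a square in $\mathbb Q_p$.

At the three primes $\equiv1\pmod8$, this gives (7). So $d\in\{1,n\}$. At the prime $\equiv7\pmod8$, it then determines the sign: $e\sim2^j$ or $-ne\sim2^j$. Therefore, up to squares, $(f_1,f_2)$ is $2^j(g_1,g_2)$ or $2^j(g_2,g_1)$.

The substitution $(y,z)\mapsto(-y,z)$ interchanges $f_1$ and $f_2$, and $(y,z)\mapsto(2z,y)$ doubles both. So we can arrange that $f_i\sim g_i$ for $i=1,2$. Finally $z\ne0$ since $f<0$, and we scale to $z=1$. ∎

**Proposition 5.2.** *Let $\tau>2$ be rational, with $v_2(\tau-1)\ge6$ and $v_3(\tau+1)=4$. Suppose $v_w(\tau)<0$ for some split prime $w$. Then $(*_\tau)$ has a solution with $z=1$.*

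*Proof.* Put $\Delta=\tau^2-1$. Then $v_2(\Delta)\ge7$, $v_3(\Delta)=4$, and $v_w(\Delta)$ is even. Choose $w^*\in\{w,-w\}$ with $w^*\equiv1\pmod8$. We seek $s=X/Y$, and use the linear forms
$$\ell_1=X,\qquad\ell_2=Y,\qquad\ell_3=Y-X,\qquad\ell_4=\tau^2Y-X=\ell_3+\Delta Y .$$
Let $T_0$ be the set of primes at which $\tau$ or $\Delta$ is not a unit. It contains $2$, $3$ and $w$. Modulo any prime outside $T_0$, the four forms are pairwise independent. Choose distinct primes $r_1,\dots,r_4\equiv3\pmod8$ outside $T_0$, and put $T=T_0\cup\{r_1,\dots,r_4\}$.

**Step 1: local points.** We use parameters $\mu\in\{\pm1\}$, $\xi,\nu\in\mathbb Z_w^\times$ and $k_1,\dots,k_4\in\{0,1\}$, to be fixed later. Define points $\mathbf x_v\in\mathbb Q_v^2$ by
$$\mathbf x_\infty=(2,\operatorname{sgn}w^*),\quad\mathbf x_2=(-47,1),\quad\mathbf x_3=(-1-3\mu,-1),\quad\mathbf x_w=(\xi,w^*\nu).$$
For the other $p\in T_0$, fix $\mathbf x_p=(1,p^{2N})$ with $N$ so large that all $\ell_i(\mathbf x_p)$ have even valuation. At $r_i$, choose an integral point where $\ell_i$ has valuation $2k_i$ and the other three forms are units. This is possible by pairwise independence, since $r_i\ge5$.

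Put
$$c_i=\operatorname{sgn}\ell_i(\mathbf x_\infty)\prod_{p\in T}p^{\,v_p(\ell_i(\mathbf x_p))}.$$
The valuations of $(\ell_1,\dots,\ell_4)$ are $(0,0,4,4)$ at $2$, $(0,0,1,1)$ at $3$, and $(0,1,0,2v_w(\tau)+1)$ at $w$. Therefore
$$c_1\sim1,\qquad c_2\sim w^*,\qquad c_3\sim-3,\qquad c_4\sim3w^*. \tag{8}$$

**Step 2: prime values.** By strong approximation, choose $\mathbf x_0\in\mathbb Z[1/T]^2$ and a power $M$ of $\prod_{p\in T}p$ such that every $\mathbf x\in\mathbf x_0+M\mathbb Z^2$ satisfies
$$\ell_i(\mathbf x)/\ell_i(\mathbf x_p)\in1+p^4\mathbb Z_p\qquad(p\in T,\ 1\le i\le4). \tag{9}$$
The affine forms $\psi_i(\mathbf n)=\ell_i(\mathbf x_0+M\mathbf n)/c_i$ take integer values prime to $T$ on $\mathbb Z^2$. Their linear parts are pairwise independent and are positive at $\mathbf x_\infty$. No prime $p\notin T$ divides all values of their product, since $p\ge5$ and four lines do not cover $\mathbb F_p^2$.

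By (F5), there is $\mathbf x=(X,Y)\in\mathbb Z[1/T]^2$ satisfying (9) with
$$\ell_i(\mathbf x)=c_ip_i,\qquad p_i\notin T\text{ prime}.$$
By (8) and (9), the square class of $p_i$ in $\mathbb Q_p$, for $p\in T_0$, depends only on $\mathbf x_p$. At $2$, the values $\ell_i(\mathbf x_2)$ are $-47,\,1,\,48,\,48+\Delta$, with square classes $1,1,3,3$. So
$$p_1\equiv p_2\equiv p_4\equiv1,\qquad p_3\equiv7\pmod8 .$$
The $p_i$ are distinct. Indeed, a prime outside $T$ dividing two of the $\ell_i(\mathbf x)$ divides all four, and $p_1\ne p_3$.

Put $\delta=-\bigl(\frac{w^*}3\bigr)$. The points at $3$ and $w$ give
$$\Bigl(\frac{p_1}3\Bigr)=-1,\quad\Bigl(\frac{p_2}3\Bigr)=\delta,\quad\Bigl(\frac{p_4}3\Bigr)=-\mu\delta,\quad\Bigl(\frac{p_1}w\Bigr)=\Bigl(\frac\xi w\Bigr),\quad\Bigl(\frac{p_2}w\Bigr)=\Bigl(\frac\nu w\Bigr).$$

**Step 3: the graph.** We do not control $\bigl(\frac{p_1}{p_2}\bigr)$, so we work with the symmetric signs
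$$\varepsilon_{ij}=\Bigl(\frac{p_i}{p_j}\Bigr)\Bigl(\frac{p_1}{p_2}\Bigr).$$
The values of the forms at $\mathbf x$ satisfy:

- $\ell_3\equiv\ell_2$ and $\ell_4\equiv\tau^2\ell_2\pmod{p_1}$;
- $\ell_3\equiv\ell_4\equiv-\ell_1\pmod{p_2}$;
- $\tau^2\ell_3\equiv-\Delta\ell_1\pmod{p_4}$.

Take Legendre symbols, and use (8) and quadratic reciprocity. This gives
$$\varepsilon_{12}=1,\qquad\varepsilon_{14}=-1,\qquad\varepsilon_{23}=\delta,$$
$$\varepsilon_{13}=-\Bigl(\frac\xi w\Bigr),\qquad\varepsilon_{24}=\delta\Bigl(\frac\nu w\Bigr),\qquad\varepsilon_{34}=-\Bigl(\frac{3\Delta}{p_4}\Bigr).$$
Since $p_4\equiv1\pmod8$, the symbol $\bigl(\frac{3\Delta}{p_4}\bigr)$ is the product of the $\bigl(\frac{p_4}p\bigr)$ over odd primes $p$ with $v_p(3\Delta)$ odd. These primes lie in $T_0$, include $3$, and exclude $w$. So $\varepsilon_{34}$ is $\mu$ times a sign that is independent of the parameters and of $\mathbf x$.

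Thus all $\varepsilon_{ij}$ depend only on $\mu,\xi,\nu$, and we can prescribe $\varepsilon_{13},\varepsilon_{24},\varepsilon_{34}$ freely. Fix $\mu,\xi,\nu$ so that the pairs with $\varepsilon_{ij}=-1$ are exactly
$$\{14,\,34,\,23\}\ \text{ if }\delta=-1,\qquad\{13,\,14,\,24\}\ \text{ if }\delta=1 .$$
In each case these pairs form a path on four vertices. The graph of Lemma 5.1 is this path or its complement, according to the value of $\bigl(\frac{p_1}{p_2}\bigr)$. The complement of a path on four vertices is again such a path.

**Step 4: condition (6).** Put $g_1=-p_1p_3$ and $g_2=p_2p_4$. Condition (6) reads
$$\eta(p_1)=\varepsilon_{12}\varepsilon_{14},\quad\eta(p_2)=\varepsilon_{12}\varepsilon_{23},\quad\eta(p_3)=\varepsilon_{23}\varepsilon_{34},\quad\eta(p_4)=\varepsilon_{14}\varepsilon_{34}.$$
The right-hand sides are now fixed, independently of $k_1,\dots,k_4$. By (9), $p_i\equiv\ell_i(\mathbf x_2)/c_i\pmod{16}$. Changing $k_i$ from $0$ to $1$ multiplies $c_i$ by $r_i^2\equiv9\pmod{16}$ and leaves the other $c_j$ unchanged. So it changes $\eta(p_i)$ and no other $\eta(p_j)$. We may therefore fix the $k_i$ so that (6) holds.

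With these parameters, take $\mathbf x=(X,Y)$ from Step 2 and put $s=X/Y$. By (8),
$$3s(1-s)\sim3\ell_1\ell_3\sim g_1,\qquad3(\tau^2-s)\sim3\ell_2\ell_4\sim g_2 .$$
Lemma 5.1 supplies the required $y$. ∎

## 6. Proofs of Theorem A and Corollary C

Let $\Lambda=\{t\in\mathbb Q:v_2(t)\ge0,\ v_3(t)\ge0\}$. By (F2), $\mathbb Q\setminus\Lambda$ is an $\exists_3$-set.

**Inert poles.** Take $v_0=3$ and $(a,c,d)=(\tfrac14,\,96,\,-\tfrac83)$, so that $L_a=\mathbb Q(\sqrt2)$. This triple is admissible:

- $L_a$ is real and $3$ is inert in it;
- $v_3(c)=1$, $v_3(d)=-1$, $e=85/8192\equiv2\pmod3$, and $X^2+X+2$ is irreducible over $\mathbb F_3$;
- the prime $2$ satisfies (c), since $m_2=2$, $v_2(c)=5$ and $v_2(d)=3$, while all primes $p>3$ satisfy (b).

Let $D_1$ be the set of $t$ for which (3) is soluble with $\lambda=1+3t$. Equivalently, $t\in D_1$ if and only if there are $x,y,z\in\mathbb Q$ with
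$$y^2-2z^2=P\cdot\bigl(1-\tfrac83P\bigr),\qquad P=x^2+96(1+3t)x+96 .$$
This is an $\exists_3$-set. By Proposition 3.2, it contains no integer, and it contains every $t\in\Lambda$ with an inert prime in its denominator.

**Split poles.** Put
$$u(t)=8(2t^2+1)^2-1,\qquad\tau(t)=162\,u(t)^2-1 .$$
Let $D_2$ be the set of $t$ for which $(*_{\tau(t)})$ has a solution with $z=1$.

Let $t\in\Lambda$. Then $u\equiv7\pmod{64\mathbb Z_2}$, so $\tau-1=2(9u-1)(9u+1)$ has $v_2\ge8$. Also $u=2(4t^2+2)^2-1$ is a unit at $3$, so $v_3(\tau+1)=4$. Since $u\ge7$, we have $\tau>2$.

If a split prime $w$ divides the denominator of $t$, then $v_w(\tau)=8v_w(t)<0$. So $t\in D_2$ by Proposition 5.2.

If $t\in\mathbb Z$, then both $u$ and $\tau=2(9u)^2-1$ have the form $2x^2-1$ with $x\in\mathbb Z$. So neither has an inert prime factor. As $\tau+1=162u^2$, Proposition 4.3 gives $t\notin D_2$.

To count quantifiers, put
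$$G_1=3s(1-s)(y^2+4y+2),\qquad G_2=3(\tau(t)^2-s)(y^2-4y+2).$$
Then $t\in D_2$ if and only if $G_1$ and $G_2$ are both nonzero squares for some $s,y\in\mathbb Q$. This is equivalent to
$$\exists s,y,h\in\mathbb Q:\quad hG_1G_2\ne0\ \wedge\ (h^2+G_1-G_2)^2=4h^2G_1 . \tag{10}$$
Indeed, if $G_i=h_i^2\ne0$, choose the signs so that $h=h_1+h_2\ne0$. Conversely, given (10), the number $h_1=(h^2+G_1-G_2)/(2h)$ satisfies $h_1^2=G_1$ and $(h-h_1)^2=G_2$. So $D_2$ is an $\exists_3$-set.

Every prime greater than 3 is split or inert. Hence
$$\mathbb Q\setminus\mathbb Z=(\mathbb Q\setminus\Lambda)\cup D_1\cup D_2$$
is an $\exists_3$-set. Applying (F1) and clearing denominators proves Theorem A. ∎

**Proof of Corollary C.** We follow [ZS] and [D2, §6]. Let $A\subseteq\mathbb N$ be recursively enumerable but not recursive. By [S1, Theorem 1.1(i)], there is an integer polynomial $g$ such that $n\in\mathbb N$ lies in $A$ exactly when $g(n,y_1,\dots,y_9)=0$ has an integer solution with $y_9\ge0$. Thus $n\notin A$ if and only if
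$$\forall y_1,\dots,y_9\in\mathbb Q:\quad\bigvee_i(y_i\notin\mathbb Z)\ \vee\ (y_9<0)\ \vee\ g(n,y_1,\dots,y_9)\ne0 .$$
By the three-square theorem, $y<0$ if and only if $y\ne0$ and one of $-y$, $-2y$ is a sum of three rational squares. Together with Theorem A, this shows that the disjunction needs only three existential quantifiers. A decision procedure for $\forall_9\exists_3$-sentences would therefore decide $A$. ∎
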